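\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\head}{\mathsf{head}}
\newcommand{\tail}{\mathsf{tail}}
\newcommand{\src}{\mathsf{src}}
\newcommand{\snk}{\mathsf{snk}}
\newcommand{\rk}{\mathsf{rank}}
\newcommand{\cls}{\mathsf{class}}
\newcommand{\rep}{\mathsf{rep}}
\newcommand{\E}{\mathbb{E}}

\title{A 1.77-Inapproximability Bound for $k$-Vertex-Connectivity\\ via Ordered Coupled Paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The minimum-cost $k$-Vertex-Connected Spanning Subgraph problem ($k$-VCSS) asks for a cheapest spanning subgraph that survives the failure of any $k-1$ vertices. Its approximation algorithms have been improved many times, but the only known lower bound is APX-hardness. We prove that, for every $\varepsilon>0$ and every sufficiently large constant $k$, the problem is NP-hard to approximate within
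\[
1+\frac{1}{2(\sqrt e-1)}-\varepsilon\qquad(\approx 1.7707-\varepsilon).
\]
This holds even for increasing the connectivity by one with links of unit cost, whereas the corresponding edge-connectivity problem has a $1.393$-approximation. It also holds for the rooted problem, which has a $2$-approximation, and for digraphs. The main idea is to encode with vertex cuts a hierarchy of path problems in which every link serves two paths.
\end{abstract}

\section{Introduction}
A network can be protected against failures of its edges or of its vertices, and a recurring question in survivable network design is whether the second kind of protection is harder to optimize. A graph is \emph{$k$-vertex-connected} if it has more than $k$ vertices and stays connected after the deletion of any $k-1$ of them. In $k$-VCSS, we are given a graph with nonnegative edge costs and seek a $k$-vertex-connected spanning subgraph of minimum cost. A basic special case is the \emph{$k$-Vertex-Connectivity Augmentation Problem} ($k$-VCAP). Its input is a $(k-1)$-vertex-connected graph $G=(V,E)$ and a set $L$ of non-adjacent vertex pairs, called \emph{links}. The task is to find a smallest $F\subseteq L$ such that $G+F$ is $k$-vertex-connected.

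For $k=2$ and unit costs, algorithms for vertex-connectivity have followed those for edge-connectivity closely. Jabal Ameli, Kobayashi, and Noguchi~\cite{JKN} obtained the ratio $\frac{21}{16}+\varepsilon$ by adapting tools from the edge version. The current ratios are $\frac97+\varepsilon$ for vertices and $\frac{59}{48}+\varepsilon$ for edges~\cite{J,NT}. For general costs and larger $k$, Cheriyan and V\'egh~\cite{CV} gave a $6$-approximation when $|V|$ is large compared with $k$, and Nutov~\cite{Nutov} gave a $(4+\varepsilon)$-approximation for every fixed $k$. Constant ratios for all $k$ were obtained very recently, for augmentation by Belgi and Nutov~\cite{BN} and for $k$-VCSS in~\cite{Const}. In contrast, the strongest lower bound we are aware of is APX-hardness, with an unspecified constant close to one~\cite{KKL,GHJS}. Our main result is a lower bound of
\[
\alpha:=1+\frac1{2(\sqrt e-1)}=1.7707\ldots
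\]

\begin{theorem}\label{thm:main}
For every $\varepsilon>0$ there is $k_0$ such that, for every fixed $k\ge k_0$, it is NP-hard to approximate $k$-VCAP within a factor of $\alpha-\varepsilon$. The same holds for each of the following problems, with all costs in $\{0,1\}$:
\begin{enumerate}
\item $k$-VCSS in undirected graphs;
\item rooted $k$-VCSS in undirected graphs, where $k$ internally disjoint paths are required from a given root to every other vertex;
\item $k$-VCSS in directed graphs.
\end{enumerate}
\end{theorem}

The rooted problem has a $2$-approximation for all $k$~\cite{FT,KR}. Its optimal ratio therefore lies between $1.77$ and $2$, unless $\mathrm P=\mathrm{NP}$.

It is instructive to compare Theorem~\ref{thm:main} with the problem of increasing the \emph{edge}-connectivity by one. For every $k$, that problem has a $1.393$-approximation with unit costs~\cite{CTZ}, and Traub and Zenklusen obtained $1+\ln2+\varepsilon$ and $1.5+\varepsilon$ with arbitrary costs~\cite{TZ}. All three numbers are below $\alpha$.

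\begin{corollary}
Unless $\mathrm P=\mathrm{NP}$, for every sufficiently large fixed $k$, vertex-connectivity augmentation with unit costs has a strictly worse approximation threshold than edge-connectivity augmentation with arbitrary costs. In particular, it has no $(1+\ln 2)$-approximation and no $\frac74$-approximation.
\end{corollary}

\paragraph*{Technical Challenges and Key Ideas}
The factor $2$ in the rooted problem comes from the two ends of a link. An optimal solution may use both ends, while an algorithm may pay for each end separately. To approach this factor, we need instances in which a link is useful at both ends only when many choices agree.

We express such instances as a problem called \emph{Coupled Paths}. There are many small digraphs, called cells, and each needs a source--sink path. Arcs are sold in pairs, with the two arcs in different cells. Vertex cuts can simulate this, because a link stops crossing a cut once its far end enters the separator. However, moving vertices into a minimum separator forces equally many out of it. This gives a system of equations for the sizes of the gadgets, which we can solve when the instance is \emph{ordered} (see Section~\ref{sec:graph}).

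Orderedness is restrictive. At one of its two ends, a purchased pair acts essentially as an interval on a line that has to be covered. Intervals are useful even when nobody has coordinated them. If unit intervals are supplied at random with density $\lambda$, then completing the cover still costs a fraction
\[
g(\lambda):=\frac{\lambda}{e^\lambda-1}
\]
of the length of the line (see Section~\ref{sec:repair}). We must therefore keep $\lambda$ small, although the supplied intervals have to cover the line exactly in an optimal solution.

To achieve this, we arrange the cells in many levels. Each cell buys intervals for the level below and receives intervals from the level above. It has \emph{two} segments, of which it must cover only one. In a coordinated solution, all the intervals it receives fall on one segment and tile it. Without coordination they are spread over both, with density $\frac12$. This gives the ratio $1+g(\frac12)=\alpha$.

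Orderedness causes two further difficulties (see Sections~\ref{sec:instance} and~\ref{sec:repair}). First, two cells may share only one pair of arcs. We handle this with many copies of each cell. Second, different positions on a line must be supplied by different types of cells, so a solution could favor some positions over others. We prevent this by choosing the types at a random scale.

\paragraph*{Related Work}
The zero-cost edges and the restriction on links in Theorem~\ref{thm:main} are both necessary. With unit costs on all edges, $k$-VCSS has a $(1+\frac1k)$-approximation~\cite{CT}. If every vertex pair is a link, $k$-VCAP is solvable in polynomial time~\cite{Vegh}. When connectivity is required only between specified pairs, much stronger hardness is known~\cite{KKL,CCK}, but those reductions rely on having no requirement for most pairs.

Our proof uses several earlier ideas. Controlling separators by adding many free edges goes back to Kortsarz, Krauthgamer, and Lee~\cite{KKL}. Our gadgets use vertex sets that lie inside the neighborhood of another such set. This is the obstacle to uncrossing studied by Jackson and Jord\'an~\cite{JJ} and by Cheriyan and V\'egh~\cite{CV}. Turning disagreement between many provers into an independent random cover is Feige's idea for Set Cover~\cite{Feige}. The averaging over scales is a standard martingale argument.

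\section{Preliminaries}
We write $[n]=\{1,\dots,n\}$ and $x^+=\max\{x,0\}$. For a vertex set $S$ of a graph, $N(S)$ is the set of vertices outside $S$ that have a neighbor in $S$.

\subsection{Label Cover}
An instance of \emph{Label Cover} consists of a bipartite graph $(U,W;\mathcal E)$, alphabets $\Sigma_U$ and $\Sigma_W$, and a map $\pi_f\colon\Sigma_U\to\Sigma_W$ for each $f\in\mathcal E$. A labeling $\varphi$ \emph{satisfies} $f=uv$, where $u\in U$ and $v\in W$, if $\pi_f(\varphi(u))=\varphi(v)$. The \emph{value} of the instance is the largest fraction of edges satisfied by a labeling. We use the following consequence of the PCP theorem and parallel repetition.

\begin{lemma}[\cite{ALMSS,Raz}; see~\cite{Feige} for regularity]\label{lem:lc}
For every $\delta>0$ there are constants $d_U,d_W$ and finite alphabets $\Sigma_U,\Sigma_W$ for which it is NP-hard to distinguish instances of value $1$ from instances of value at most $\delta$, even if all vertices of $U$ have degree $d_U$ and all vertices of $W$ have degree $d_W$.
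\end{lemma}

\subsection{Ordered Coupled Paths}
\begin{definition}[Coupled Paths]
An instance consists of at least two disjoint digraphs, called \emph{cells}. Each cell $X$ has distinct nodes $\src(X)$ and $\snk(X)$. Each arc is either \emph{free} or belongs to exactly one \emph{coupler}. A coupler $e$ has a positive cost $c(e)$ and consists of two arcs $e_X$ and $e_Y$ in distinct cells $X$ and $Y$. We write $a\succeq b$ if node $a$ reaches node $b$ by zero or more free arcs, and we require that
\begin{itemize}
\item any two cells are joined by at most one coupler, and
\item $\tail(e_X)\not\succeq\head(e_X)$ for every arc $e_X$ of a coupler.
\end{itemize}
A set of couplers is \emph{feasible} if, in every cell, the source reaches the sink using free arcs and arcs of these couplers. The minimum cost of a feasible set is denoted by $\opt$.
\end{definition}

An instance is \emph{bipartite} if its cells can be called even or odd so that every coupler joins an even cell to an odd one.

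\begin{definition}[ordered instance]\label{def:ordered}
An instance is \emph{$\Delta$-ordered} if every cell has at most $\Delta$ nodes and at most $\Delta$ couplers, all costs are integers in $[\Delta]$, and the nodes have ranks in $\{0,\dots,\Delta\}$ with the following property. For every coupler $e$ and both ways of naming its cells $X$ and $Y$,
\begin{equation}\label{eq:order}
\rk(\head(e_X))>\rk(a)\quad\text{for every node $a$ of $Y$ with }a\not\succeq\head(e_Y).
\end{equation}
\end{definition}

Theorem~\ref{thm:main} is an immediate consequence of the next two lemmas.

\begin{lemma}\label{lem:graph}
For every $\Delta$ there is $k_0$ with the following property. For every fixed $k\ge k_0$, a feasible bipartite $\Delta$-ordered instance can be transformed in polynomial time into an instance with the same optimal value of any of the problems in Theorem~\ref{thm:main}.
\end{lemma}

\begin{lemma}\label{lem:main}
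For every $\varepsilon>0$ there is $\Delta$ such that it is NP-hard to approximate feasible bipartite $\Delta$-ordered instances of Coupled Paths within a factor of $\alpha-\varepsilon$.
\end{lemma}

We prove Lemma~\ref{lem:graph} in Section~\ref{sec:graph} and Lemma~\ref{lem:main} in Sections~\ref{sec:instance}--\ref{sec:repair}.

\section{From Cells to Vertex Cuts (Proof of Lemma~\ref{lem:graph})}\label{sec:graph}
We construct a graph whose separators of size $k-1$ describe the source--sink cuts of the cells.

\subsection{Construction of the Graph}
\paragraph*{Vertices}
Each node $a$ is represented by a nonempty vertex set $B(a)$, called its \emph{block}. For each coupler $e$ joining $X$ and $Y$, with $c=c(e)$, we give $X$ the \emph{auxiliary} vertices $x^e_1,\dots,x^e_{c-1}$ and give $Y$ the auxiliary vertices $y^e_1,\dots,y^e_{c-1}$. Let $V_X$ consist of the blocks and the auxiliary vertices of $X$, and put
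\[
V^+_{X,e}=\bigcup_{a\,\succeq\,\head(e_X)}B(a),\qquad V^-_{X,e}=V_X\setminus V^+_{X,e}.
\]

There is also a \emph{core} $K$. It is the disjoint union of a vertex $r$, a two-element set $P(b)$ for each node $b$, and a set $K_X$ for each cell $X$. For a node $b$ of $X$, define
\[
M(b)=P(b)\ \cup\bigcup_{e:\ \head(e_X)=b}\bigl(V^-_{Y,e}\setminus\{y^e_1,\dots,y^e_{c(e)-1}\}\bigr).
\]
Here and below, $Y$ denotes the other cell of $e$, and $y^e_i$ denotes an auxiliary vertex of $e$ in that cell. We choose the sizes so that
\begin{align}
|B(b)|&=|M(b)|+\mathbf 1[b=\src(X)]-\mathbf 1[b=\snk(X)],\label{eq:size}\\
|K_X|&=k-|V_X|-\sum_{e\text{ at }X}|V^+_{Y,e}|.\label{eq:pad}
\end{align}
By~\eqref{eq:order}, the set $M(b)$ contains blocks only of nodes with rank smaller than that of $b$. Hence~\eqref{eq:size} defines the block sizes by induction on the rank. They are positive and bounded by a function of $\Delta$. We can therefore choose $k_0$, depending only on $\Delta$, so that $|K_X|\ge k/2$ for all $X$ whenever $k\ge k_0$. In particular, $|K|>k$.

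\paragraph*{Edges}
The graph $G$ has the following edges.
\begin{enumerate}
\item The core $K$ and each set $V_X$ are cliques.
\item Each $V_X$ is completely joined to $K_X$, and $B(a)$ is completely joined to $P(b)$ whenever $a\succeq b$.
\item For each coupler $e$ joining $X$ and $Y$, the set $V^+_{X,e}$ is completely joined to $V_Y$, and $V^+_{Y,e}$ is completely joined to $V_X$. In addition, $x^e_iy^e_i$ is an edge for $1\le i<c(e)$.
\end{enumerate}

\paragraph*{Links}
For each coupler $e$, with $c=c(e)$, choose vertices $x^e_0\in B(\tail(e_X))$ and $y^e_c\in B(\tail(e_Y))$. The links of $e$ are
\[
x^e_{i-1}y^e_i\qquad(i=1,\dots,c).
\]
Their ends lie in $V^-_{X,e}$ and $V^-_{Y,e}$, so they are not edges of $G$. Reversing the indices exchanges the roles of $X$ and $Y$. We may thus use the above notation from the viewpoint of either cell.

\subsection{Fragments}
A \emph{fragment} is a nonempty set $S$, disjoint from $K$, with $|N(S)|\le k-1$ in $G$. A set $Q$ of nodes of $X$ is a \emph{cut} of $X$ if it contains the source, avoids the sink, and is not left by any free arc.

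\begin{lemma}\label{lem:frag}
Every fragment $S$ satisfies $|N(S)|=k-1$. The fragments are exactly the sets
\[
S=A\cup\bigcup_{b\in Q}B(b),
\]
where $Q$ is a cut of a cell $X$, and $A$ is a set of auxiliary vertices of $X$ that contains $x^e_1,\dots,x^e_{c(e)-1}$ whenever $\head(e_X)\in Q$.
\end{lemma}
\begin{proof}
Let $S$ be nonempty and disjoint from $K$. If $S$ meets both $V_X$ and $V_Y$ for distinct cells, then $N(S)\supseteq K_X\cup K_Y$, so $S$ is not a fragment. Assume that $S\subseteq V_X$.

Let $Q$ be the set of nodes $b$ such that $a\succeq b$ for some node $a$ whose block meets $S$. Let $A$ be the set of auxiliary vertices $x^e_i$ of $X$ with $x^e_i\in S$ or $\head(e_X)\in Q$. Note that $S$ meets $V^+_{X,e}$ if and only if $\head(e_X)\in Q$. Thus $N(S)$ is the union of
\[
V_X\setminus S,\qquad K_X,\qquad\bigcup_{e\text{ at }X}V^+_{Y,e},\qquad\bigcup_{b\in Q}M(b),\qquad\{y^e_i: x^e_i\in A\}.
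\]
All sets appearing here are pairwise disjoint, because distinct couplers at $X$ lead to distinct cells. Put $\widehat S=A\cup\bigcup_{b\in Q}B(b)$, which contains $S$. By~\eqref{eq:pad} and~\eqref{eq:size},
\begin{align*}
|N(S)|&=k-|S|+\sum_{b\in Q}|M(b)|+|A|\\
&=k+|\widehat S\setminus S|-\mathbf 1[\src(X)\in Q]+\mathbf 1[\snk(X)\in Q].
\end{align*}
This is at least $k-1$, with equality if and only if $S=\widehat S$ and $Q$ is a cut.
\end{proof}

A link \emph{covers} a fragment $S$ if one of its ends is in $S$ and the other is outside $S\cup N(S)$.

\begin{lemma}\label{lem:cover}
The graph $G$ is $(k-1)$-vertex-connected. For a set $F$ of links, $G+F$ is $k$-vertex-connected if and only if every fragment is covered by a link of $F$.
\end{lemma}
\begin{proof}
Suppose that deleting a set $J$ of at most $k-1$ vertices disconnects $G+F$. Since $K\setminus J$ is a clique, some component $S$ is disjoint from $K$. All its neighbors in $G+F$ are in $J$. By Lemma~\ref{lem:frag}, $S$ is a fragment with $N(S)=J$ and $|J|=k-1$, and no link of $F$ covers it. Taking $F=\emptyset$ proves the first statement.

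Conversely, if a fragment $S$ is not covered, then $N(S)$ separates $S$ from $r$ in $G+F$.
\end{proof}

\subsection{Equality of the Optimal Values}
\begin{proof}[Proof of Lemma~\ref{lem:graph}]
Let $S\subseteq V_X$ be a fragment with cut $Q$, and let $e$ be a coupler at $X$ with cost $c$. If $\head(e_X)\in Q$, then $V_Y\subseteq N(S)$ and no link of $e$ covers $S$. Otherwise,
\begin{equation}\label{eq:link}
x^e_{i-1}y^e_i\text{ covers }S\iff x^e_{i-1}\in S\text{ and }(i=c\text{ or }x^e_i\notin S).
\end{equation}

\begin{claim}
The links of a feasible set of couplers cover all fragments.
\end{claim}
\begin{proof}
Let $S\subseteq V_X$ be a fragment with cut $Q$. Some chosen coupler $e$ has $\tail(e_X)\in Q$ and $\head(e_X)\notin Q$. Then $x^e_0\in S$. Take the largest $i\le c(e)$ with $x^e_{i-1}\in S$ and apply~\eqref{eq:link}.
\end{proof}

\begin{claim}
If $F$ covers all fragments, then the couplers all of whose links are in $F$ form a feasible set.
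\end{claim}
\begin{proof}
Suppose that these couplers fail in a cell $X$. The nodes reachable from the source form a cut $Q$. Let $S$ consist of the blocks of $Q$ and the following auxiliary vertices for each coupler $e$ at $X$.
\begin{itemize}
\item If $\head(e_X)\in Q$, take all of $x^e_1,\dots,x^e_{c(e)-1}$.
\item If $e_X$ leaves $Q$, then some link of $e$ is missing from $F$. Let $x^e_{i-1}y^e_i$ be such a link, and take $x^e_1,\dots,x^e_{i-1}$.
\item Otherwise, take none.
\end{itemize}
By Lemma~\ref{lem:frag}, $S$ is a fragment. By~\eqref{eq:link}, no link of $F$ covers it, a contradiction.
\end{proof}

A coupler $e$ has exactly $c(e)$ links, so the $k$-VCAP instance has optimal value $\opt$. Giving cost $0$ to the edges and cost $1$ to the links yields an equivalent instance of $k$-VCSS. An uncovered fragment is separated from $r$ by $k-1$ vertices, so the rooted problem with root $r$ is equivalent as well.

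For the directed problem, replace each edge of $G$ by two opposite arcs of cost $0$. Add, at cost $0$, all arcs from $K$ to the even cells and all arcs from the odd cells to $K$. Direct each link from its even cell to its odd cell.

Suppose that strong connectivity fails after a link set $F$ is added and a set $J$ of at most $k-1$ vertices is deleted. Then some nonempty set $S$, disjoint from $K$, has all its out-neighbors in $J$ or all its in-neighbors in $J$. In the first case $S$ avoids the odd cells, since $|K|>k$. Its out-neighborhood through arcs of cost $0$ is then $N(S)$, so $S$ is a fragment not covered by $F$. The second case is symmetric. Conversely, if a fragment $S$ is not covered, then deleting $N(S)$ destroys all paths from $S$ to $r$ when its cell is even, and all paths from $r$ to $S$ when its cell is odd. Hence the same link sets are feasible.
\end{proof}

\section{Construction of the Instance}\label{sec:instance}
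In this section we turn a Label Cover instance from Lemma~\ref{lem:lc} into an instance of Coupled Paths. The construction depends on integer constants $D,w,C,h\ge2$, which are fixed later. Put
\[
n=Cw,\qquad m=n-w+1,\qquad T=2n.
\]

The elements of $[T]$ are \emph{positions}. We identify the position $(\sigma-1)n+i$ with the pair $(\sigma,i)\in\{1,2\}\times[n]$. It belongs to \emph{segment} $\sigma$, and its \emph{class} is $\cls(\sigma,i)=(\sigma,i\bmod w)$. Let $\Omega$ be the set of the $2w$ classes. A set of positions \emph{covers segment} $\sigma$ if, for every $x\in[m]$, it contains some $(\sigma,i)$ with $x\le i\le x+w-1$. In other words, position $(\sigma,i)$ stands for the interval $[i-w+1,i]$. The positions of any single class cover their segment.

A \emph{letter} is an element of $[T]^h$, and letters are ordered lexicographically. Finally, let $\Gamma=\Sigma_U\times\{1,2\}$. We identify $\Gamma$ with a cyclic group in an arbitrary way.

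\subsection{Cells and Couplers}
The cells lie on levels $0,\dots,D$. A cell on level $\ell$ is a tuple
\[
Z=(\tau,f,s,P),
\]
where the \emph{type} $\tau$ is a sequence of $\ell$ letters, $f\in\mathcal E$, $s\in\Gamma$, and $P$ is a \emph{plan} of level $\ell$. Every such tuple is a cell. Level $D$ has a single, empty plan. A plan of level $\ell<D$ is any choice of the following data:
\begin{itemize}
\item a map $\omega\colon\Sigma_W\to\Omega$;
\item a \emph{scale} $t\in[h]$ and a letter $\rho$;
\item for each position $j$, a letter $\rho_j$, numbers $o_j\in[d_W]$ and $o'_j\in[d_U]$, an element $s_j\in\Gamma$, and a plan $P_j$ of level $\ell+1$.
\end{itemize}
Let $N_\ell$ be the number of cells on level $\ell$. It equals $|\mathcal E|$ times a constant. All these data are independent and uniform in a uniformly random cell of a given level.

Let $Z=(\tau,f,s,P)$ be a cell on level $\ell<D$, and let $v$ be the end of $f$ in $W$. For a position $j$, let $f_j=u_jv$ be the $o_j$-th edge at $v$, and let $f'_j$ be the $o'_j$-th edge at $u_j$. Let $\nu_j$ be the letter whose first $t-1$ entries are those of $\rho$, whose $t$-th entry is $j$, and whose remaining entries are those of $\rho_j$. Then
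\begin{equation}\label{eq:letters}
\nu_1<\nu_2<\dots<\nu_T.
\end{equation}
For $\gamma\in\Gamma$, define the cell
\[
X(Z,j,\gamma)=(\tau\nu_j,\ f'_j,\ s_j+\gamma,\ P_j)
\]
on level $\ell+1$. For $\gamma=(\beta,\sigma')$, we create a coupler $e(Z,j,\gamma)$ joining $Z$ and $X(Z,j,\gamma)$ if and only if
\begin{equation}\label{eq:exist}
\omega(\pi_{f_j}(\beta))=\cls(j).
\end{equation}
We call $Z$ its \emph{child}, $X(Z,j,\gamma)$ its \emph{parent}, $j$ its \emph{position}, and $\gamma$ its \emph{label}. Its cost is $1/(CN_\ell)$; we rescale to integers at the end.

Distinct pairs $(j,\gamma)$ give distinct cells $X(Z,j,\gamma)$, so two cells are joined by at most one coupler. The parity of the level makes the instance bipartite.

\begin{lemma}\label{lem:uniform}
For every cell $X$ on level $\ell+1$ and every $\gamma\in\Gamma$, exactly $CN_\ell/N_{\ell+1}$ couplers have parent $X$ and label $\gamma$. Their total cost is $1/N_{\ell+1}$.
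\end{lemma}
\begin{proof}
Choose $Z$ on level $\ell$ and $j\in[T]$ uniformly. The letter $\nu_j$ is uniform, and so is the edge $f'_j$, by regularity. Thus $X(Z,j,\gamma)$ is uniform on level $\ell+1$. The map $\omega$ is independent of this cell, of $j$, and of $f_j$. Hence~\eqref{eq:exist} holds with conditional probability $1/(2w)$. The required number is $N_\ell T/(2wN_{\ell+1})=CN_\ell/N_{\ell+1}$.
\end{proof}

\subsection{The Digraph of a Cell}
Every cell has a sink and a \emph{spine}
\[
z(1,0),z(1,1),\dots,z(1,n),\ z(2,0),z(2,1),\dots,z(2,n).
\]
The source is $z(1,0)$. A free arc goes from each spine node to its predecessor in this list, and another goes from $z(2,m)$ to the sink. The couplers contribute the following arcs.
\begin{itemize}
\item In its child, a coupler with position $(\sigma,i)$ has the arc from $z(\sigma,(i-w)^+)$ to $z(\sigma,i)$.
\item In a parent $X$, the couplers with label $\gamma=(\beta,\sigma)$ form a directed path, in any order. We call it the \emph{route} $\gamma$ of $X$, and call $\sigma$ its \emph{side}. The heads of its arcs are new nodes, called \emph{route nodes}. A route of side $1$ starts at $z(1,m)$, and its last node has a free arc to the sink. A route of side $2$ starts at the source, and its last node has a free arc to $z(2,0)$.
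\end{itemize}
The two extreme levels get additional free arcs. On level $0$, we add one from the source to the sink. On level $D$, we add one from the source to $z(1,m)$ and one from $z(2,0)$ to the sink.

No free arc enters a route node or leaves a sink, and below level $D$ free arcs never lead forward along the spine. Hence no tail of a coupler arc reaches its head by free arcs.

Given a set $F$ of couplers, call a route \emph{complete} if all its couplers are in $F$. The \emph{positions of $F$ at $Z$} are the positions of the couplers of $F$ with child $Z$.

\begin{lemma}\label{lem:feasible}
Cells on level $0$ impose no condition on $F$. A cell on level $D$ has a source--sink path if and only if it has a complete route. For a cell $Z$ on a level $1,\dots,D-1$, the following hold.
\begin{enumerate}
\item If $Z$ has a complete route of side $\sigma$ and the positions of $F$ at $Z$ cover segment $\sigma$, then $Z$ has a source--sink path.
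\item If $Z$ has a source--sink path, then it has a complete route. If, moreover, all its complete routes have the same side $\sigma$, then the positions of $F$ at $Z$ cover segment $\sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
The statements on levels $0$ and $D$ are immediate. In the other cells, the arc of position $(\sigma,i)$ leads from an index below $x$ to an index at least $x$ exactly when $x\le i\le x+w-1$. Therefore $z(\sigma,0)$ reaches $z(\sigma,m)$ within segment $\sigma$ if and only if that segment is covered. This proves the first statement.

If no route of side $2$ is complete, then the nodes $z(2,i)$ are unreachable. The path must then reach $z(1,m)$ within segment $1$ and follow a complete route of side $1$. If no route of side $1$ is complete, then the path must pass through $z(2,m)$. It can enter segment $2$ only at $z(2,0)$, after a complete route of side $2$, so segment $2$ is covered.
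\end{proof}

In particular, the set of all couplers is feasible: \eqref{eq:exist} need not hold at any given position, but every cell on a level $1,\dots,D-1$ has routes of both sides, and a route of side $2$, followed by the free arcs back to $z(1,m)$ and a route of side $1$, is a source--sink path.

\begin{lemma}\label{lem:ordered}
After all costs are multiplied by a common factor, the instance is $\Delta$-ordered for a constant $\Delta$ independent of the size of the Label Cover instance.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:uniform}, the number of nodes and couplers of a cell is bounded by a constant. Each $N_\ell/|\mathcal E|$ is a constant integer, so the costs can be scaled to bounded integers.

The types form a rooted tree of constant size, in which the children of $\tau$ are the types $\tau\nu$. Traverse it by depth-first search in increasing order of letters. Let $\mathsf{in}(\tau)<\mathsf{out}(\tau)$ be the times at which $\tau$ is entered and left, all times being distinct positive integers. In a cell of type $\tau$, give every route node rank $\mathsf{in}(\tau)$. If the cell is below level $D$, give the spine node of position $j$ rank $\mathsf{out}(\tau\nu_j)$. Give all other nodes rank $0$.

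Consider a coupler with position $j$, child $Z$ of type $\tau$, and parent $X$ of type $\tau\nu_j$. Its head in $Z$ has rank $\mathsf{out}(\tau\nu_j)$, which exceeds the rank of every node of $X$. Its head in $X$ has rank $\mathsf{in}(\tau\nu_j)$. A node of $Z$ that does not reach the head in $Z$ by free arcs is a route node, the sink, or an earlier spine node. Its rank is therefore $0$, $\mathsf{in}(\tau)$, or $\mathsf{out}(\tau\nu_{j'})$ for some $j'<j$. By~\eqref{eq:letters}, each of these is smaller than $\mathsf{in}(\tau\nu_j)$. Thus~\eqref{eq:order} holds in both directions.
\end{proof}

From now on we use the unscaled costs.

\begin{lemma}\label{lem:yes}
If the Label Cover instance has value $1$, then $\opt\le D$.
\end{lemma}
\begin{proof}
Let $\varphi$ satisfy all edges. For a cell $Z=(\tau,uv,s,P)$ on a level $\ell\ge1$, let $\sigma(Z)$ be the segment of the class $\omega(\varphi(v))$ if $\ell<D$, and let $\sigma(Z)=1$ if $\ell=D$. Buy the route $(\varphi(u),\sigma(Z))$ of $Z$. By Lemma~\ref{lem:uniform}, the total cost is $D$.

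Let $Z$ lie on a level $1,\dots,D-1$, and let $j$ be a position of class $\omega(\varphi(v))$. The cells $X(Z,j,\gamma)$, $\gamma\in\Gamma$, have the same edge and the same plan. Hence they all buy a route with the same label $\gamma^*=(\varphi(u_j),\sigma')$. Since $\pi_{f_j}(\varphi(u_j))=\varphi(v)$, the coupler $e(Z,j,\gamma^*)$ exists. It lies on route $\gamma^*$ of $X(Z,j,\gamma^*)$, so it has been bought. Thus all positions of this class are present at $Z$, and they cover segment $\sigma(Z)$. By Lemma~\ref{lem:feasible}, the solution is feasible.
\end{proof}

\section{Charging Argument}\label{sec:charge}
We now bound from below the cost of a feasible set $F$ when the Label Cover instance has small value.

In each cell $X$ on a level $\ell\ge1$, select one complete route from each side that has a complete route. Let $A(X)\subseteq\Gamma$ be the set of labels of the selected routes. By Lemma~\ref{lem:feasible}, $|A(X)|\in\{1,2\}$. Let $\theta_\ell$ be the fraction of cells on level $\ell$ with $|A(X)|=2$.

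Call the couplers on selected routes \emph{primary}, and the other couplers of $F$ \emph{secondary}. We charge primary couplers to their parents and secondary couplers to their children. By Lemma~\ref{lem:uniform}, the primary couplers have total cost
\begin{equation}\label{eq:primary}
\sum_{\ell=1}^D(1+\theta_\ell).
\end{equation}

For a set $I$ of positions, let $\rep_\sigma(I)$ be the least number of positions that must be added to $I$ to cover segment $\sigma$. Put $\rep(I)=\min\{\rep_1(I),\rep_2(I)\}$. Let $I(Z)$ be the set of positions of the primary couplers with child $Z$. If $Z$ lies on a level $1,\dots,D-1$ and $|A(Z)|=1$, then Lemma~\ref{lem:feasible} shows that at least $\rep(I(Z))$ secondary couplers are charged to $Z$.

The next lemma says that $I(Z)$ is no more helpful than a random set of positions.

\begin{lemma}\label{lem:repair}
For every $\eta>0$ there are $w,C,h$, and $\delta>0$ with the following property. Suppose that the Label Cover instance has value at most $\delta$, and let $1\le\ell<D$. Then one can assign numbers $\lambda(Z)\in[\frac12,1]$ to the cells on level $\ell$ so that, for a uniformly random such cell,
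\[
\E\,\lambda(Z)=\frac{1+\theta_{\ell+1}}2
\qquad\text{and}\qquad
\E\Bigl(g(\lambda(Z))-\frac{\rep(I(Z))}C\Bigr)^+\le\eta.
\]
\end{lemma}

Its proof occupies Section~\ref{sec:repair}. We first deduce Lemma~\ref{lem:main} from it. The remaining point is that a cell can avoid its repairs by buying routes of both sides, and that this also helps its children. We show that these two benefits together are smaller than the price of the second route.

\begin{proof}[Proof of Lemma~\ref{lem:main}]
The function $g$ is convex on $(0,\infty)$. Indeed, $g''(\lambda)$ has the sign of $(\lambda-2)e^\lambda+\lambda+2$, which vanishes at $0$ and has derivative $(\lambda-1)e^\lambda+1\ge0$. Put
\[
g_0=g(\tfrac12)=\alpha-1<0.7708,\qquad
\kappa=-g'(\tfrac12)=\frac{1-\sqrt e/2}{(\sqrt e-1)^2}<0.4174.
\]
Then $\kappa>0$, $g(\lambda)\ge g_0-\kappa(\lambda-\frac12)$, and
\begin{equation}\label{eq:numbers}
g_0+\kappa/2<1.
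\end{equation}

Choose $D$ and $\eta$ so that $(1-\frac1D)(g_0-\eta)>g_0-\varepsilon$. Take $w,C,h,\delta$ from Lemma~\ref{lem:repair}, and apply the construction of Section~\ref{sec:instance} to the instances of Lemma~\ref{lem:lc}. It takes polynomial time, and the result is $\Delta$-ordered by Lemma~\ref{lem:ordered}. If the value is $1$, then $\opt\le D$ by Lemma~\ref{lem:yes}.

Suppose that the value is at most $\delta$, and let $F$ be feasible. For $1\le\ell<D$, the secondary couplers charged to level $\ell$ cost at least
\begin{align*}
\E\Bigl[\mathbf 1[|A(Z)|=1]\,\frac{\rep(I(Z))}C\Bigr]
&\ge\E\bigl[\mathbf 1[|A(Z)|=1]\,g(\lambda(Z))\bigr]-\eta\\
&\ge(1-\theta_\ell)g_0-\kappa\,\E\bigl[\lambda(Z)-\tfrac12\bigr]-\eta\\
&=(1-\theta_\ell)g_0-\tfrac\kappa2\,\theta_{\ell+1}-\eta,
\end{align*}
where the second inequality uses $\lambda(Z)\ge\frac12$. Adding these bounds to~\eqref{eq:primary} and using~\eqref{eq:numbers}, we obtain
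\begin{align*}
c(F)&\ge D+(D-1)(g_0-\eta)+\Bigl(1-g_0-\frac\kappa2\Bigr)\sum_{\ell=1}^D\theta_\ell\\
&\ge D+(D-1)(g_0-\eta)\\
&>(\alpha-\varepsilon)D.
\end{align*}
An $(\alpha-\varepsilon)$-approximation would therefore distinguish the two cases of Lemma~\ref{lem:lc}.
\end{proof}

\section{Repairing a Cover (Proof of Lemma~\ref{lem:repair})}\label{sec:repair}
We first treat independent random positions. We then show that all positions of $I(Z)$ have nearly the same density and are nearly independent. Throughout, we use that adding a position to $I$ never increases $\rep_\sigma(I)$ and decreases it by at most one.

\subsection{Independent Positions}
\begin{lemma}\label{lem:iid}
For every $\eta>0$ there are $w$ and $C$ such that the following holds for all $\lambda\in[\frac12,1]$. If $I$ contains each position independently with probability $\lambda/w$, then
\[
\E\bigl(g(\lambda)-\rep(I)/C\bigr)^+\le\eta/2.
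\]
\end{lemma}
\begin{proof}
Put $p=\lambda/w$ and fix a segment $\sigma$. Scan the points $x=1,\dots,m$. If $x$ is covered neither by $I$ nor by a previously added position, add the position $(\sigma,x+w-1)$, and call this event $E_x$. The points at which we pay are not covered by $I$ and are at least $w$ apart. Hence the number of payments is exactly $\rep_\sigma(I)$.

The event $E_x$ depends only on positions with index at most $x+w-1$. It implies that those with indices $x,\dots,x+w-1$ are absent from $I$. A point $y$ is not covered by $I$ with probability $(1-p)^w$, and in that case exactly one event $E_x$ with $y-w<x\le y$ occurs. Given this $E_x$, the point $y$ is not covered by $I$ precisely when $y-x$ further positions are absent. Therefore,
\[
(1-p)^w=\sum_{x=\max\{1,\,y-w+1\}}^y\Pr[E_x]\,(1-p)^{y-x}.
\]
Summing over $y\in[m]$ gives
\[
m(1-p)^w\le\E[\rep_\sigma(I)]\cdot\frac{1-(1-p)^w}p.
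\]
Since $m\ge(C-1)w$, it follows that
\[
\frac{\E[\rep_\sigma(I)]}C\ge\Bigl(1-\frac1C\Bigr)\frac{\lambda}{(1-\lambda/w)^{-w}-1}.
\]
The last fraction tends to $g(\lambda)\le1$ uniformly on $[\frac12,1]$ as $w\to\infty$. Fix $w$ so that it is at least $g(\lambda)-\eta/4$.

The variable $\rep_\sigma(I)$ depends on $n$ independent indicators, each of which changes it by at most one. Its variance is thus at most $n$, by the Efron--Stein inequality. Adding the expected deviations of the two segments, we get
\[
\E\bigl(g(\lambda)-\rep(I)/C\bigr)^+\le\frac\eta4+\frac1C+\frac{2\sqrt n}C=\frac\eta4+\frac1C+2\sqrt{\frac wC}.
\]
This is at most $\eta/2$ for large $C$.
\end{proof}

\subsection{Equal Densities}
Let $Z=(\tau,uv,s,P)$ be a uniformly random cell on level $\ell$. Write $\rho_{<t}$ for the first $t-1$ entries of $\rho$, and put
\[
\Xi=(\tau,v,t,\rho_{<t}).
\]
For each position $j$, define
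\[
A_j=\{\gamma\in\Gamma:\gamma\in A(X(Z,j,\gamma))\},\qquad
B_j=\{\pi_{f_j}(\beta):(\beta,\sigma')\in A_j\}.
\]
By~\eqref{eq:exist} and the definition of primary couplers,
\begin{equation}\label{eq:served}
j\in I(Z)\iff\cls(j)\in\omega(B_j).
\end{equation}
Given $\Xi$, the set $B_j$ is determined by $(\rho_j,o_j,o'_j,s_j,P_j)$. Hence $B_1,\dots,B_T$ and $\omega$ are conditionally independent.

For a word $y$ of length at most $h$ over $[T]$, let $\mu_{\tau,v}(y)\in[1,2]$ be the expectation of $|A(X)|$ for the following random cell $X=(\tau\nu,f',s',P')$. The letter $\nu$ is a uniform extension of $y$, the edge $f'$ is a uniform edge at a uniform neighbor of $v$, and $s'$ and $P'$ are uniform. Define
\[
\lambda(Z)=\tfrac12\,\mu_{\tau,v}(\rho_{<t}),\qquad\mu_j=\mu_{\tau,v}(\rho_{<t}\,j).
\]
Both are functions of $\Xi$. Averaging over $\Xi$ makes $X$ uniform on level $\ell+1$, so
\begin{equation}\label{eq:mean}
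\E\,\lambda(Z)=\frac{1+\theta_{\ell+1}}2.
\end{equation}

For each fixed $\gamma$, the element $s_j+\gamma$ is uniform. Hence, given $\Xi$, the cell $X(Z,j,\gamma)$ has the distribution used to define $\mu_j$, whatever $\gamma$ is. Summing over $\gamma$ gives
\begin{equation}\label{eq:expsize}
\E\bigl[|B_j|\bigm|\Xi\bigr]\le\E\bigl[|A_j|\bigm|\Xi\bigr]=\mu_j.
\end{equation}

\begin{lemma}\label{lem:scale}
$\displaystyle\frac1T\sum_{j=1}^T\E\,|\mu_j-2\lambda(Z)|\le\frac1{2\sqrt h}$.
\end{lemma}
\begin{proof}
Fix $\tau$ and $v$. As the entries of a uniform letter are revealed, the values of $\mu_{\tau,v}$ on its prefixes form a martingale in $[1,2]$. The expected squares of its $h$ increments sum to at most $\frac14$. For uniform $t$, $\rho$, and $j$, the difference $\mu_j-2\lambda(Z)$ is distributed as a uniformly chosen increment. Its expected square is therefore at most $1/(4h)$, and the Cauchy--Schwarz inequality finishes the proof.
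\end{proof}

\subsection{Near Independence}
\begin{lemma}\label{lem:disjoint}
If the Label Cover instance has value at most $\delta$, then $B_1,\dots,B_T$ are pairwise disjoint with probability at least $1-2T^2\delta$.
\end{lemma}
\begin{proof}
Fix $\tau$, $t$, and $\rho_{<t}$. The vertex $v$ remains uniform in $W$. For a position $j$, a vertex $u'\in U$, and $\beta\in\Sigma_U$, put
\[
p_j(u',\beta)=\sum_{\sigma'=1}^2\Pr\bigl[(\beta,\sigma')\in A(X)\bigr].
\]
Here $X=(\tau\nu,f',s',P')$, where $\nu$ is a uniform extension of $\rho_{<t}\,j$, the edge $f'$ is uniform at $u'$, and $s',P'$ are uniform. These numbers do not depend on $v$, and $\sum_\beta p_j(u',\beta)\in[1,2]$. For $\zeta\in\Sigma_W$, put
\[
q_j(v,\zeta)=\frac1{d_W}\sum_{f''=u'v\in\mathcal E}\ \ \sum_{\beta:\ \pi_{f''}(\beta)=\zeta}p_j(u',\beta).
\]
Then $\Pr[\zeta\in B_j\mid\Xi]\le q_j(v,\zeta)$ and $\sum_\zeta q_j(v,\zeta)\le2$.

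Label each $u'\in U$ randomly, with probabilities proportional to $p_j(u',\cdot)$. Label each $v\in W$ by a maximizer of $q_j(v,\cdot)$. In expectation, this satisfies at least a fraction $\frac12\E_v\max_\zeta q_j(v,\zeta)$ of the edges. Hence $\E_v\max_\zeta q_j(v,\zeta)\le2\delta$.

For $j\ne j'$, conditional independence now gives
\[
\Pr[B_j\cap B_{j'}\ne\emptyset]\le\E_v\sum_\zeta q_j(v,\zeta)\,q_{j'}(v,\zeta)\le2\,\E_v\max_\zeta q_j(v,\zeta)\le4\delta.
\]
A union bound over the $\binom T2$ pairs completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:repair}]
Take $w$ and $C$ from Lemma~\ref{lem:iid}. Then choose $h$ and $\delta$ so that $1/(2\sqrt h)\le\eta/4$ and $2T^2\delta\le\eta/4$. The first assertion is~\eqref{eq:mean}. For the second, we couple $I(Z)$ with a set of independent positions in two steps.

First, define maps $\omega_1,\dots,\omega_T\colon\Sigma_W\to\Omega$. If the sets $B_j$ are pairwise disjoint, let $\omega_j$ agree with $\omega$ on $B_j$ and take fresh uniform values elsewhere. Otherwise, let all values be fresh. In both cases the maps $\omega_j$ are independent and uniform, given $\Xi$ and the sets $B_j$. Put
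\[
I'=\{j:\cls(j)\in\omega_j(B_j)\}.
\]
By~\eqref{eq:served} and Lemma~\ref{lem:disjoint}, $\Pr[I'\ne I(Z)]\le\eta/4$. Given $\Xi$, the events $j\in I'$ are independent, and by~\eqref{eq:expsize} their probabilities are at most $\mu_j/(2w)$.

Second, given $\Xi$, couple $I'$ position by position with a set $I''$ that contains each position independently with probability $\lambda(Z)/w$. We can do so with
\[
\Pr[j\in I'\setminus I''\mid\Xi]\le\frac{(\mu_j-2\lambda(Z))^+}{2w}.
\]
Since $T=2Cw$, Lemma~\ref{lem:scale} gives $\E|I'\setminus I''|/C\le1/(2\sqrt h)\le\eta/4$.

Finally, $\rep(I')\ge\rep(I'')-|I'\setminus I''|$ and $g\le1$. Therefore,
\begin{align*}
\E\Bigl(g(\lambda(Z))-\frac{\rep(I(Z))}C\Bigr)^+
&\le\Pr[I'\ne I(Z)]+\frac{\E|I'\setminus I''|}C+\E\Bigl(g(\lambda(Z))-\frac{\rep(I'')}C\Bigr)^+\\
&\le\frac\eta4+\frac\eta4+\frac\eta2=\eta,
\end{align*}
where the last term is bounded by applying Lemma~\ref{lem:iid} for each value of $\Xi$.
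\end{proof}

This completes the proofs of Lemma~\ref{lem:main} and Theorem~\ref{thm:main}.

\section{Concluding Remarks}
We have shown that spanning vertex-connectivity problems are NP-hard to approximate within $1.77$, already for augmentation by one at a constant connectivity. The result has two limitations. The constant $k_0$ is very large, so nothing follows for small values such as $k=2$. The bound also falls short of the factor $2$ known for the rooted problem.

The second limitation is tied to Definition~\ref{def:ordered}. Let $e$ and $e'$ be two couplers at a cell $Z$, each of which has its higher-ranked head in $Z$. If neither of these two heads reached the other by free arcs, then~\eqref{eq:order} would give a cycle of strict inequalities between ranks. So these heads are always linearly ordered, as they are on our spine, and this is what lets a solution profit from uncoordinated purchases. It remains open whether this structure can be turned into an algorithm whose ratio is below $2$ by a constant independent of $k$, and whether $\alpha$ is the true threshold.

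\end{document}
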